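\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Finiteness of the Nahm points of modular Nahm sums in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

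\begin{document}
\maketitle

\begin{abstract}
Fix a rank $r$ and a symmetrizer. We prove that the modular Nahm sums of this rank and symmetrizer, with arbitrary
positive-definite rational matrix and arbitrary rational shifts, have only finitely many Nahm points. In particular
only finitely many Nahm fields occur, and their degrees are bounded. This was known in rank at most two and, for equal
steps, in rank three. The radial expansion at $q=1$ cannot give such a result, so we use the exponentially small terms
at the integer cusps. A congruence modulo large primes makes the linear relations between their asymptotic series
rigid, and an induction over the scales of a lattice shows that the terms forbidden by modularity cannot all cancel.
\end{abstract}

\medskip
\noindent\textit{2020 Mathematics Subject Classification.} Primary 11F03; Secondary 11G50, 11P84, 33D15, 41A60.\\
\textit{Keywords.} Nahm sums, modular functions, saddle points, Kummer congruences, heights.

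{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}\label{sec:intro}
A Nahm sum is a $q$-hypergeometric series built from a positive-definite quadratic form in $r$ variables, and Nahm's
problem \cite{Nah,Z} asks which of these series are modular. Each has an algebraic point, its Nahm point, which governs
the growth as $q\to1$ and whose Bloch class is torsion in the modular case \cite{CGZ,Miz}. From rank two on there are
infinitely many modular sums, so the finiteness one can hope for concerns the Nahm points. Hakimoglu-Brown \cite{HB1}
bounded their degree by $24$ in rank two. He then classified the modular sums of rank two with equal steps \cite{HB2},
and proved that in rank three with equal steps there are finitely many Nahm points \cite{HB3}. Here we prove
finiteness in all ranks.

\paragraph{Setting.} Fix $r\ge1$ and positive integers $d=(d_1,\dots,d_r)$. Write $A[n]=n^{\mathsf T}An$ and
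$\e(t)=e^{2\pi it}$. A \emph{datum} $(A,B,c)$ consists of a symmetric positive-definite $A\in M_r(\Q)$, a vector
$B\in\Q^r$ and $c\in\Q$. Put $q=\e(\tau)$ and
\[
F(q)=\sum_{n\in\Z_{\ge0}^r}\frac{q^{Q(n)}}{(q^{d_1};q^{d_1})_{n_1}\cdots(q^{d_r};q^{d_r})_{n_r}},\qquad
Q(n)=\tfrac12A[n]+B\cdot n .
\]
Nahm's original sums have $d=(1,\dots,1)$. The symmetrizable matrix of \cite{Miz} is $A\diag(d)^{-1}$. To a point $x$
we attach the coordinates
\[
u_i=-d_i^{-1}\log x_i,\qquad w_i=-\log(1-x_i).
\]
The \emph{Nahm point} $x^0$ is the unique solution in $(0,1)^r$ of $w=Au$, that is, of
$1-x_i=\prod_jx_j^{A_{ij}/d_j}$. Its coordinates are written $u^0,w^0$, and $K=\Q(x^0)$ is the \emph{Nahm field}.

\paragraph{Modularity.} The datum is \emph{modular} if $q^cF$ is a modular function for a subgroup of finite index in
$\mathrm{SL}_2(\Z)$, with poles allowed at the cusps. We use only one consequence. Let $F_j(h)$ be the value of $F$ at
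$\tau=j+ih/2\pi$, where $j\in\Z$. Then for $h>0$ there is a convergent expansion
\begin{equation}\label{eq:cusp}
F_j(h)=e^{ch}\sum_v\alpha_ve^{v/h},
\end{equation}
in which $v$ runs through a decreasing arithmetic progression of \emph{real} numbers.

\begin{theorem}[main]\label{thm:main}
For every $r$ and $d$, the Nahm points of the modular data $(A,B,c)$ form a finite set.
\end{theorem}

\begin{corollary}\label{cor:main}
For given $r$ and $d$, the modular data have finitely many Nahm fields, so $[K:\Q]\le C(r,d)$. Their matrices lie in
finitely many affine spaces $\{A:Au=w\}$. Only finitely many of these matrices have a Nahm point with multiplicatively
independent coordinates.
\end{corollary}
The last assertion holds because $Au=w$ determines a rational matrix $A$ when the $u_i$ are independent over $\Q$.

\paragraph{Scope.} Nothing is assumed about the sizes or the denominators of $A$, $B$ and $c$. The proof is by
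contradiction and gives no value for $C(r,d)$. Our constant may also depend on $d$, whereas the bound in \cite{HB1}
does not.

\paragraph{Outline of the proof.}
\begin{enumerate}
\item Write $F_j$ as a sum of integrals indexed by rational twists $\xi$ of the Nahm equations. By \eqref{eq:cusp}, the
asymptotic series of small twists with a common non-real critical value must cancel (Section~\ref{sec:saddle}).
\item Prove a congruence for these series modulo large primes (Section~\ref{sec:cong}) and a height bound for the saddle
points (Section~\ref{sec:heights}). Together they control every linear relation with a bounded number of terms
(Section~\ref{sec:rigid}).
\item Deduce that modular Nahm points cannot approach the boundary of the cube (Section~\ref{sec:limit}).
\item Show that if the small twists are not almost orthogonal to $u^0$, the cancellation spreads over a whole lattice
coset (Section~\ref{sec:lattice}). This would make too many theta series vanish (Section~\ref{sec:theta}).
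\item Conclude from almost orthogonality that a convergent sequence of modular Nahm points is constant
(Section~\ref{sec:proof}).
\end{enumerate}

\paragraph{External inputs.} No machine computation is used. Besides the saddle-point method, lattice reduction and the
basic theory of heights, we use the congruences of Kummer and von Staudt, Cassels' embedding theorem, Siu's criterion,
resolution of singularities and the Weil--Estermann bound.

\paragraph{Known examples.} The following family, one of those studied in \cite{HB3}, shows why the radial equations
used in \cite{HB1} cannot bound the degree in general. For $\ell=1/N$ the Durfee rectangle identity gives
\[
\sum_{n\in\Z_{\ge0}^3}\frac{q^{n_1n_2+\frac12(n_1-n_2+\ell n_3)^2+n_3^2}}{(q;q)_{n_1}(q;q)_{n_2}(q;q)_{n_3}}
=\frac1{(q;q)_\infty}\sum_{n\ge0}\frac{q^{n^2}}{(q;q)_n}\sum_{m\in\Z}q^{\frac12(m+\ell n)^2}.
\]
By Poisson summation the expansion at $q=1$ agrees to all orders with that of the modular sum with $\ell=0$. But the Nahm
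point has $x_3=\frac{\sqrt5-1}2$ and $x_2/x_1=x_3^{1/N}$, so its degree is unbounded.

\paragraph{Relation to earlier work.} The radial method is developed in \cite{Z,VZ} and extended to roots of unity in
\cite{GZ,Miz}. The contour integral below is that of Meinardus, as presented in \cite{Z}. For rank two with unequal
steps see also \cite{Uneq}. Two results quoted in \cite[\S2.4]{HB3}, from reference [9] of that paper, are close to
Step~2. One bounds the height of Nahm points with equal steps in every rank. The other uses a congruence to show that
the critical value is quadratic along curves on which the radial coefficients are constant. We need versions for complex
saddle points, for linear relations and for varying matrices, and we prove them here. Our height argument is Habegger's
\cite{Hab}. Our congruence was suggested by the Frobenius gluing of Garoufalidis, Scholze, Wheeler and Zagier
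\cite{GSWZ}. Short vectors of the lattice $\{n\in\Z^r:An\in\Z^r\}$ also occur, for $r=2$ and under a torsion hypothesis,
in work of Fang \cite{Fang}.

\paragraph{Sequences.} We work with a sequence of data, whose index $\nu$ is suppressed, and with a nonprincipal
ultrafilter on the indices. Each assertion about sequences is meant for almost all $\nu$, and limits, $O$ and $o$ are
taken along the ultrafilter unless they refer to $h\to0$. So a sequence in a compact set converges and a sequence in a
finite set is constant. \emph{Fixed} means independent of $\nu$, and a \emph{finite} set of sequences has a fixed number
of members. The \emph{Zariski limit} of a sequence of points in a variety is the smallest closed set containing almost
all of them. It is irreducible, and the sequence avoids each of its fixed proper closed subsets.

\section{Twisted saddle points}\label{sec:saddle}
\subsection{The integrals}
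From now on $q=e^{-h}$ and $b=B-d/2$. Let $\varphi(w)=\sum_i\varphi_i(w_i)$, where $\varphi_i(w_i)=d_i^{-1}\Li_2(e^{-w_i})$.
Then
\[
\nabla\varphi=-u,\qquad \nabla^2\varphi=Y(x):=\diag\Bigl(\frac{1-x_i}{d_ix_i}\Bigr).
\]
Let $\kappa_g=(2^{1-g}-1)\mathsf B_g/g!$, where $\mathsf B_g$ is the Bernoulli number; $\kappa_g=0$ for odd $g$. For $\Re w_i>0$,
\begin{equation}\label{eq:poch}
-\log(q^{d_i/2}e^{-w_i};q^{d_i})_\infty=\sum_{k\ge1}\frac{e^{-kw_i}}{2k\sinh(kd_ih/2)}
\sim\sum_{g\ge0}\kappa_gd_i^gh^{g-1}\varphi_i^{(g)}(w_i).
\end{equation}
For a \emph{twist} $\xi\in\Q^r$ let $\chi_j(\xi)$ be the mean value of $\e(jQ(n)-\xi\cdot n)$ over $n\in\Z^r$. Write each
$q^{d_in_i/2}/(q^{d_i};q^{d_i})_{n_i}$ as a Fourier coefficient of $1/(q^{d_i/2}e^{-w_i};q^{d_i})_\infty$ and apply Poisson
summation in $n\in\Z^r$. This gives
\begin{equation}\label{eq:poisson}
F_j(h)=\sum_\xi\chi_j(\xi)I(2\pi i\xi),\qquad
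I(\zeta)=\frac{(2\pi h)^{-r/2}}{\sqrt{\det A}}\int_{[-\pi,\pi]^r}
\frac{\exp\bigl(A^{-1}[w+\zeta-hb]/2h\bigr)}{\prod_i(q^{d_i/2}e^{-w_i};q^{d_i})_\infty}\,dy,
\end{equation}
with $w=w^0+iy$. The phase is $\frac12A^{-1}[w+\zeta]+\varphi(w)$, and its saddle points are the solutions of
\[
Au-w=\zeta .
\]
For $\zeta\in2\pi i\Q^r$ a nondegenerate saddle point $x$ is algebraic. Let $\Phi(A,B;x)=1+O(h)$ be the normalized formal
expansion of the integral at a nondegenerate saddle point $x$. By Wick's formula its coefficients are rational
functions of $(A,B,x)$ over $\Q$, regular where $\det A$, the $x_i$ and $\det(A^{-1}+Y(x))$ are nonzero.

A \emph{quadratic phase} on a lattice coset is a function $\e(R)$, with $R$ a real polynomial of degree at most two.

\begin{lemma}[Gauss sums]\label{lem:gauss}
Let $R(n)=\frac12A'[n]+B'\cdot n$ have rational coefficients, and let $\psi(\xi)$ be the mean of $\e(R(n)-\xi\cdot n)$.
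The support of $\psi$ is a coset of $\Z^r+A'\Z^r$, on which $\psi$ is a constant times a quadratic phase. If $B'=0$,
the support lies in $\frac12(\Z^r+A'\Z^r)$.
\end{lemma}
\begin{proof}
The shift $n\mapsto n+k$ gives $\psi(\xi)=\e(R(k)-\xi\cdot k)\psi(\xi-A'k)$. On the support, therefore,
$\xi\cdot k\equiv R(k)\pmod1$ for all $k\in\Z^r$ with $A'k\in\Z^r$. These $k$ form the dual lattice of $\Z^r+A'\Z^r$, and
$2R(k)\in\Z$ for them if $B'=0$.
\end{proof}

\subsection{Coordinates at a base point}
Choose a fixed \emph{base point} $x_*\in(0,1)^r$, with coordinates $u_*,w_*$, and put $Y=Y(x_*)$,
\[
H=A+Y^{-1},\quad P=-(A^{-1}+Y)^{-1},\quad M=PA^{-1}=-Y^{-1}H^{-1},\quad \beta=-Mb,\quad \|\xi\|^2=H^{-1}[\xi].
\]
Uniformly in $A$, the matrix $P$ is bounded and $|M\xi|=O(\|\xi\|)$, where $|\cdot|$ is the Euclidean norm. The vector
$\beta$ may be unbounded.

Write $w=w_*+t$. Let $\tilde\varphi(t)$ be $\varphi(w_*+t)$ minus its Taylor polynomial of degree two, and set
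\begin{equation}\label{eq:coords}
\lambda=\nabla\tilde\varphi=u_*-u-Yt,\quad s=t-P\lambda,\quad U=\tilde\varphi(t)-\tfrac12P[\lambda],\quad
\Delta=\det\bigl(1-P(Y(x)-Y)\bigr).
\end{equation}
For complex $P$ in a bounded set and $s$ in a small fixed ball, $x,\lambda,U,\Delta$ are holomorphic functions of
$(P,s)$, and $U=O(|s|^3)$. With $\varphi_{i,n}=\varphi_i^{(n)}(w_{*i})$ define
\[
S(t)=\sum_i\sum_{g+k\ge3}\kappa_gd_i^g\varphi_{i,g+k}\,h^{g-1}\frac{t_i^k}{k!},\qquad
\Omega(P,\beta;s)=\exp\Bigl(\frac h2P[\partial_s]+h\beta\cdot\partial_s\Bigr)e^{S(s)}.
\]
Give $t$ and $s$ weight $1$ and $h$ weight $2$. All terms of $S$ have positive weight, so $\Omega\in\C((h))[[s]]$. It is
the formal Gaussian mean of $e^S$ with centre $s+h\beta$ and covariance $hP$. Expanding the same mean about its critical
point $t=s+P\lambda$ gives
\begin{equation}\label{eq:Omega}
\Omega(P,\beta;s)=e^{U/h}\,e^{\beta\cdot\lambda}\Delta^{-1/2}\,\tilde\Phi(P,\beta;x),\qquad \tilde\Phi=1+O(h).
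\end{equation}
The coefficients of $\tilde\Phi$ are polynomials in $P$, $\beta$, the $1/x_i$ and $1/\Delta$.

Put $z=\zeta+w_*-Au_*$ and complete the square in \eqref{eq:poisson}. The saddle point has $s=Mz$, and up to a factor
independent of $\zeta$ the expansion of $I(\zeta)$ there is
\begin{equation}\label{eq:square}
\exp\Bigl(\frac{u_*\cdot z+\frac12H^{-1}[z]}h-b\cdot H^{-1}z\Bigr)\,\Omega(P,\beta;Mz).
\end{equation}
In particular $\tilde\Phi(P,\beta;x)/\Phi(A,B;x)$ is independent of $x$.

\subsection{Cancellation}
Suppose that the Nahm points tend to $x_*$, and fix a sufficiently small $\eta>0$. For real $\xi$ with $\|\xi\|<\eta$ let
$x(\xi)$ be the saddle point of $I(2\pi i\xi)$ with coordinate $s(\xi)=s(0)+2\pi iM\xi$. Here $x(0)=x^0$, and $s(0)=o(1)$ is
real. The critical value is
\begin{equation}\label{eq:V}
V(\xi)=V_*+2\pi i\,\ell(\xi)-2\pi^2\|\xi\|^2+U(P,s(\xi)),
\end{equation}
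with $V_*$ real and $\ell$ a real linear form. We have $\nabla V(0)=2\pi iu^0$ and
$H[u^0]=u^0\cdot w^0+Y^{-1}[u^0]=O(1)$. So $u^0\cdot\xi$ and $\ell(\xi)$ are $O(\|\xi\|)$.
Call $\xi$ \emph{small} if $\|\xi\|=o(1)$. On the ball $V(0)-\Re V(\xi)\asymp\|\xi\|^2$, and for small $\xi$
\begin{equation}\label{eq:V2}
V(\xi)=V(0)+2\pi i\,u^0\cdot\xi-(2\pi^2+o(1))\|\xi\|^2 .
\end{equation}
Given a sequence of integers $j$, the \emph{amplitude} of a twist $\xi$ is the series
\begin{equation}\label{eq:amp}
a(\xi)=\chi_j(\xi)\,\e(-b\cdot H^{-1}\xi)\,e^{\beta\cdot\lambda}\Delta^{-1/2}\,\tilde\Phi(P,\beta;x(\xi))\in\C[[h]].
\end{equation}

\begin{proposition}\label{prop:cancel}
\textup{(a)} Every modular datum has $\Phi(A,B;x^0)=e^{ch}$.

\textup{(b)} Consider modular data with $x^0\to x_*$. If $\xi_0$ is small and $V(\xi_0)\notin\R$, then the amplitudes of the
twists with $V(\xi)=V(\xi_0)$ have sum zero.
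\end{proposition}
\begin{proof}
The positive constants $c_1,c_2,\epsilon,T$ below depend only on $x_*,d,\eta$. Implied constants in estimates as
$h\to0$ may depend on the datum and on $j$.

The first term of the series for $\Li_2$ gives $\Re\varphi(w^0+iy)\le\varphi(w^0)-c_1|y|^2$ on $[-4,4]^r$. So on the contour the
real part of the phase is at most
\[
V(0)-\tfrac12A^{-1}[y+2\pi\xi]-c_1|y|^2\le V(0)-c_2\|\xi\|^2 .
\]
For a single datum, with $x_*=x^0$ and $j=0$, the twist $0$ therefore dominates exponentially. Comparison with
\eqref{eq:cusp} gives (a). In (b), the twists with $\|\xi\|\ge\eta$ contribute $O(e^{(V(0)-\epsilon)/h})$.

Say that $g(h)$ has \emph{type} $T$ if it has an asymptotic series whose $N$-th remainder is $O(N!(Th)^N)$, uniformly in
$N$ and $0<h<1$. If that series is zero, then $g=O(e^{-1/(2Th)})$. We claim that for $\|\xi\|<\eta$ the function
$e^{-V(\xi)/h}I(2\pi i\xi)$ has a type $T$ independent of the datum.

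Move the real part of $w$ from $w^0$ to $w^1=\Re w(\xi)$. Both $w^1-w^0$ and $A^{-1}(w^1-w^0)=\Re u(\xi)-u^0$ are $O(\eta)$.
So on the side faces of the deformation the real part of the phase is at most $V(0)-c_1\pi^2+O(\eta)$, and these faces
are negligible. On the new contour write $w=w(\xi)+iy$. By comparison of second derivatives of $\varphi$ with those at
$w^0+iy$, the real part of the phase is at most $\Re V(\xi)-\frac12A^{-1}[y]-\frac12c_1|y|^2$. Substitute
$y=(A^{-1}+Y)^{-1/2}y'$. The phase becomes $V(\xi)-\frac12y'\cdot y'$ plus a holomorphic function whose second derivatives
are uniformly small on a fixed ball. The holomorphic Morse lemma thus applies on a fixed ball, and the rest of the
contour is exponentially smaller at a fixed rate.

The $N$-th remainder in \eqref{eq:poch} is $O\bigl((d_ih)^N\sum_kk^{N-1}e^{-k\Re w_i}\bigr)$. So the remaining factor of the
integrand has a fixed type, uniformly on that ball; the factors containing $b$ are entire and affect only the implied
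constant. Integrating its Taylor series against the Gaussian, with Cauchy's estimates, proves the claim.

Shrink $\epsilon$ so that $\epsilon<1/(2T)$. Subtracting \eqref{eq:cusp} from \eqref{eq:poisson} gives a finite sum
\[
\sum_ve^{v/h}g_v(h)=O(e^{(V(0)-\epsilon)/h}),
\]
with distinct complex $v$ and with each $g_v$ of type $T$. The terms with zero asymptotic series can be absorbed in the
error. None of the others has $\Re v>V(0)-\epsilon$: those of largest real part would produce a nonzero trigonometric
polynomial in $1/h$ tending to zero. Now take $v=V(\xi_0)$, which does not occur in \eqref{eq:cusp}, and use
\eqref{eq:Omega} and \eqref{eq:square}.
\end{proof}

\section{A congruence for the formal integral}\label{sec:cong}
Let $P$ be symmetric and invertible, and let $\langle\,\cdot\,\rangle$ be the formal Gaussian mean in $t$ with centre $0$ and
covariance $hP$. Put
\[
\gamma=P^{-1}\beta,\qquad \Psi=e^{S(t)+\gamma\cdot t},\qquad
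\Theta(s)=\langle\Psi(t+s)\rangle=e^{\gamma\cdot s+hP[\gamma]/2}\,\Omega(P,\beta;s).
\]
For $n\ge2$ the number $d_i\varphi_{i,n}=(-1)^n\Li_{2-n}(1-x_{*i})$ is an integer polynomial in $1/x_{*i}$. So $\Theta$ also
makes sense for $p$-adic values of $x_*$, $P$ and $\gamma$.

\begin{proposition}\label{prop:cong}
Let $k_0\ge1$, and let $p$ be a prime which is large in terms of $k_0$ and $d$. Suppose that $x_*\in(\Z_p^\times)^r$,
$P\in\mathrm{GL}_r(\Z_p)$ and $\gamma\in\Z_p^r$, and put $L_p=(\varphi_{i,p})_i$. There is $G\in\Z_p$ such that
\[
p\,\Theta\equiv-h^p\Bigl(\partial_h+\frac{G-L_p\cdot s}{h^2}\Bigr)\Theta\pmod p
\]
holds for the coefficients of $s^\alpha h^a$ with $|\alpha|\le k_0$ and $a\le p+k_0$.
\end{proposition}
\begin{proof}
Let $\mathfrak A=\Z_p[t,h^{\pm1}]$ and $\mathfrak I=(t_1^p,\dots,t_r^p)\subset\mathfrak A$.

\emph{Moments.} We claim that, for $f\in\mathfrak A$,
\begin{equation}\label{eq:mom}
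\langle\mathfrak I\rangle\equiv0\pmod p,\qquad \langle\mathfrak I^3\rangle\equiv0\pmod{p^2},\qquad
\langle t_i^pt_j^pf\rangle\equiv-p\,h^pP_{ij}\langle f\rangle\pmod{p^2}.
\end{equation}
With $D_i=h\sum_jP_{ij}\partial_j$ we have $\langle t_i^pf\rangle=\sum_{k=1}^p\binom pk\langle t_i^{p-k}\rangle\langle D_i^kf\rangle$.
Hence $\langle t_i^pf\rangle=p\langle R_if\rangle$, where $R_i$ is the sum of $(p-1)!\,h^p\sum_jP_{ij}^p\,\partial_j^p/p!$ and an
element of $\Z_p[h,\partial]$. The operator $R_i$ preserves $\mathfrak A$, and
$R_i(t_j^pf)\equiv t_j^pR_if-h^pP_{ij}f\pmod p$. In particular $R_i\mathfrak I^2\subset\mathfrak I+p\mathfrak A$. This gives
\eqref{eq:mom}.

\emph{The polar part of $\Psi$.} Integration by parts gives $\partial^\alpha\Theta(0)=\langle f\Psi\rangle$ with $f\in\mathfrak A$ of
weight $-|\alpha|$. The mean preserves weights, so we discard all terms of $\Psi$ of weight above $2p+3k_0$. We assume
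$2p+3k_0<3p-6$. Split $S+\gamma\cdot t=S_0+S_1+S_2+S_3$ as follows. The part $S_3$ consists of the terms with $g\ge p-1$. Of
the others, $S_1$ has those with $p\le k<2p$, and $S_2$ those with $k\ge2p$. Then $S_0\in\mathfrak A$, the weights of
$S_1,S_2,S_3$ are at least $p-2$, $2p-2$, $2p-4$, and $pS_3\in\mathfrak A$. Define $\sigma_i,\sigma_i'\in\mathfrak A$, involving
only $t_i$ and $h$, by
\[
S_1+\sum_i\gamma_i\frac{t_i^p}{p!}=\sum_i\frac{t_i^p}{p!}\sigma_i,\qquad S_2=\sum_i\frac{t_i^{2p}}{2\,p!^2}\sigma_i' .
\]
The series $\exp(y-y^p/p!)$ is $p$-integral below degree $p^2$, by Wilson's theorem and the integrality of the
Artin--Hasse exponential. The terms of $S_0$ of weight at most two are multiples of $t_i$, $t_i^3/h$ and $t_i^4/h$. So
$S_0^p/p!=\sum_i\gamma_it_i^p/p!+N_1+N_2$, with $N_1\in\mathfrak A$ and $N_2\in p^{-1}\mathfrak I^3$ of weight at least $p$. Hence
\[
\Psi=\mathcal E\bigl(1+N+\tfrac12N^2+S_2+S_3\bigr),\qquad N=\sum_i\frac{t_i^p}{p!}\sigma_i+N_2,
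\]
where $\mathcal E=\exp(S_0-S_0^p/p!+N_1)\in\mathfrak A$ agrees with $\Psi$ below weight $p-2$. By \eqref{eq:mom},
\begin{equation}\label{eq:polar}
p\langle f\Psi\rangle\equiv-\frac{h^p}2\sum_{i,j}P_{ij}\bigl\langle f\mathcal E(\sigma_i\sigma_j+\delta_{ij}\sigma_i')\bigr\rangle
+\langle f\mathcal E\,pS_3\rangle\pmod p .
\end{equation}
Only terms of $\mathcal E$, $\sigma_i$, $\sigma_i'$ and $h^{-p}pS_3$ of weight bounded in terms of $k_0$ matter here.

\emph{Periodicity.} The series $\Li_{-k}(y)=\sum_mm^ky^m$ show that, as rational functions modulo $p$,
$\Li_{-k-p+1}\equiv\Li_{-k}$ for $k\ge1$ and $\Li_{1-p}\equiv\Li_0-\Li_0^p$. Thus
$\varphi_{i,n+p-1}\equiv\varphi_{i,n}$ for $n\ge3$, and $\varphi_{i,p+1}\equiv0$. The congruences of von Staudt and Kummer give
$p\kappa_{g+p-1}\equiv(1-g)\kappa_g$ for bounded $g\ge0$. So in bounded weight
\[
\sigma_i\equiv\partial_i\log\Psi+\frac{\varphi_{i,p}}h,\qquad \sigma_i'\equiv\partial_i^2\log\Psi,\qquad
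h^{-p}pS_3\equiv-\partial_h\log\Psi+\frac{G_0+L_p\cdot t}{h^2},
\]
where $G_0=\sum_i\varphi_{i,p-1}$. Now \eqref{eq:polar} reads $p\langle f\Psi\rangle\equiv-h^p\langle f\,\mathcal D\Psi\rangle$, with
\[
\mathcal D=\partial_h+\tfrac12P[\partial+L_p/h]-h^{-2}(G_0+L_p\cdot t).
\]
That is, $p\Theta\equiv-h^p\langle(\mathcal D\Psi)(t+s)\rangle$. Finally use
$\partial_h\langle g\rangle=\langle(\partial_h+\frac12P[\partial])g\rangle$ and $\langle tg\rangle=hP\langle\partial g\rangle$. The result
follows, with $G=\frac12P[L_p]-G_0$.
\end{proof}

\begin{theorem}[constant coefficients]\label{thm:const}
For each base point $x_*\in(0,1)^r$ there is $L\in\R^r$ with the following property. Let $P$ and $\beta$ be real, with $P$
symmetric and invertible, and let $\theta_\alpha\in\R((h))$ be the Taylor coefficients of
\[
\tilde\Omega(P,\beta;s):=e^{L\cdot s/h}\,\Omega(P,\beta;s).
\]
If a finite sum $\sum c_{\alpha,a}h^a\theta_\alpha$ with $c_{\alpha,a}\in\C$ vanishes, then $\sum_\alpha c_{\alpha,a}\theta_\alpha=0$
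for every $a$.
\end{theorem}
\begin{proof}
Consider all real $(P,\beta)$ and all functionals $\mathcal R=\sum_\alpha c_\alpha(h)\partial_s^\alpha|_{s=0}$, with finitely many
$c_\alpha\in\R[h^{\pm1}]$, such that $\mathcal R\Theta=0$. The conditions
\[
\mathcal R\bigl((\partial_h-h^{-2}L\cdot s)\Theta\bigr)=0
\]
form a system of real affine-linear equations in $L$. If it had no solution, a finite linear combination of them would
read $1=0$. This combination involves finitely many real numbers, including the coordinates of $x_*$ and the relevant
$\det P$. By Cassels' theorem \cite{Cas}, for infinitely many $p$ the field they generate embeds in $\Q_p$ so that the
nonzero ones become units. By Proposition~\ref{prop:cong}, for large $p$ the vector $L_p$, which depends only on $x_*$,
solves those equations modulo $p$. This is a contradiction.

Take a solution $L$ and put $\tilde\Theta=e^{L\cdot s/h}\Theta$. Then $\mathcal R\tilde\Theta=0$ implies
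$\mathcal R\partial_h\tilde\Theta=0$. So the relations among the Taylor coefficients of $\tilde\Theta$ are stable under applying
$h\,d/dh$ to the $c_\alpha$, and each power of $h$ gives a relation by itself. Complex relations are combinations of real
ones. Finally, the factor $e^{\gamma\cdot s+hP[\gamma]/2}$ changes the Taylor coefficients only by a common factor and an
invertible triangular matrix of constants.
\end{proof}

\section{Heights}\label{sec:heights}
Put $E=(1+A)^{-1}$. It lies in the compact set of real symmetric matrices with $0\le E\le1$. Let
\[
J(E,x)=E\diag(d_ix_i)+(1-E)\diag(1-x_i).
\]
\begin{lemma}\label{lem:J}
Let $0\le E\le1$ and $x\in[0,1]^r$. Then $J(E,x)$ is invertible if $x\in(0,1)^r$ or if $0<E<1$.
\end{lemma}
\begin{proof}
Let $Jv=0$ with $v$ real, and put $v'=\diag(d_ix_i)v$, $v''=\diag(1-x_i)v$, $y=v'-v''$. Then $v'=(1-E)y$ and $v''=-Ey$. So
$0\le v'\cdot v''=-(E-E^2)[y]\le0$. In the first case $v'\cdot v''=0$ gives $v=0$. In the second $y=0$, so $v'=v''=0$ and
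again $v=0$.
\end{proof}

\begin{proposition}\label{prop:height}
Let $\mathbf x=(x^{(1)},\dots,x^{(m)})$ be a sequence of $m$-tuples of algebraic saddle points of the data, with values of
$\zeta$ in $2\pi i\Q^r$. Suppose that its Zariski limit $\X\subset(\C\setminus\{0,1\})^{rm}$ meets $(0,1)^{rm}$.
\begin{enumerate}
\item[(a)] The height of $\mathbf x$ is $O(1)$.
\item[(b)] If the members of a fixed set of polynomials over $\Q$ vanish at $(A,B,c,\mathbf x)$, then for almost all $\nu$
they all vanish on $\{(A,B,c)\}\times\X$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The variety $\X$ is defined over $\overline\Q$, and we may assume $k=\dim\X\ge1$. Embed it in $\mathbb G_m^{2rm}$ by
$y=(\mathbf x,1-\mathbf x)$. The coordinates of $Ew^{(i)}-(1-E)u^{(i)}$ are rational linear forms in $\log y$, with bounded
coefficients, and they take values in $2\pi i\Q$ at our point. By Lemma~\ref{lem:J} the limiting forms are local
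coordinates on $\C^{rm}$ near a real point of $\X$ in the cube. So $k$ of them are local coordinates on $\X$ at some smooth
point. We obtain rational $k\times2rm$ matrices $R_\nu\to R_\infty$ such that $y^{R_\nu}$ is torsion and $R_\infty\log y$ is
somewhere a chart of $\X$.

For a large fixed integer $N$, take an integer matrix $R$ whose entries are within $1$ of those of $NR_\infty$. The
constants below do not depend on $N$. The image of the chart under $R\log y$ contains a ball of radius $\gg N$. So the map
$y\mapsto y^R$ from $\X$ to $\mathbb G_m^k$ has degree $\gg N^k$. On the closure of its graph in $\mathbb P^{2rm}\times\mathbb P^k$, let
$\mathcal L$ and $\mathcal M$ be the two hyperplane classes. Then $\mathcal M^k\gg N^k$, and $\mathcal M^{k-1}\mathcal L\ll N^{k-1}$
by B\'ezout's theorem.

Siu's criterion \cite[Thm.~2.2.15]{Laz} says that $D-D'$ is big if $D,D'$ are nef and $D^k>kD^{k-1}D'$. So
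$\mathcal M-\epsilon N\mathcal L$ is big for some rational $\epsilon>0$ independent of $N$. Hence
$\hgt(y^R)\ge\epsilon N\hgt(y)-O_N(1)$ outside a fixed proper closed subset of $\X$, and thus along our sequence. But there
$\hgt(y^R)=\hgt(y^{R-NR_\nu})\ll\hgt(y)$. Taking $N$ large proves (a).

(b) By Noetherianity we may assume that the set is finite, with degrees at most $D$. Consider the $\Q$-space of
polynomials of degree at most $D$ that vanish at $\mathbf x$. Over $\overline\Q$ it is cut out by evaluation at boundedly
many conjugates of $\mathbf x$, so it has bounded height by (a). By Northcott's theorem it is constant, and then its
members vanish on $\X$. It contains our polynomials specialized at the rational point $(A,B,c)$.
\end{proof}

\section{Rigidity of linear relations}\label{sec:rigid}
Fix a base point $x_*$ and a vector $L$ as in Theorem~\ref{thm:const}. Define the fixed subspace
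\[
\mathcal B=\{\lambda\in\C^r:\beta\cdot\lambda=O(1)\}.
\]
A \emph{circuit} is a minimal linearly dependent family. In this section a subscript $i$ denotes the value of a function
in \eqref{eq:coords} at $x^{(i)}$.

\begin{theorem}[rigidity]\label{thm:rigid}
Let $\X\subset(\C\setminus\{0,1\})^{rm}$ be a fixed irreducible variety containing $\mathbf x_*=(x_*,\dots,x_*)$. Suppose that,
for almost all $\nu$, the $m$ series $\Phi(A,B;x^{(i)})$ form a circuit at a general point of $\X$. Then, on a fixed
neighbourhood of $\mathbf x_*$ in $\X$:
\begin{enumerate}
\item[(a)] $U_i+L\cdot s_i$ is independent of $i$;
\item[(b)] $\lambda_i-\lambda_j\in\mathcal B$ for all $i,j$;
\item[(c)] if $m=2$, the function $\Delta_1/\Delta_2$ is independent of $\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
We treat each analytic branch of $\X$ at $\mathbf x_*$ separately. A branch is Zariski dense in $\X$. The functions in the
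statement are holomorphic on a fixed neighbourhood, so it is enough to prove identities of germs.

(a) Fix $\nu$. Suitable minors of the matrix of coefficients give a relation $\sum_i\mu_i\tilde\Phi(P,\beta;x^{(i)})=0$ on
$\X$, where each $\mu_i$ is regular at $\mathbf x_*$ and not identically zero. Put $f_i=U_i+L\cdot s_i$ and
$C_i=\mu_ie^{-\beta\cdot\lambda_i}\Delta_i^{1/2}$. By \eqref{eq:Omega},
\begin{equation}\label{eq:rel}
\sum_iC_ie^{-f_i/h}\,\tilde\Omega(P,\beta;s_i)=0 .
\end{equation}
The $f_i$ and $s_i$ vanish at $\mathbf x_*$. Modulo any power of the maximal ideal, \eqref{eq:rel} is therefore a finite
set of relations of the kind in Theorem~\ref{thm:const}. So we may differentiate the explicit factors $e^{-f_i/h}$ alone
with respect to $h$. This gives $\sum_i\mu_if_i\tilde\Phi(P,\beta;x^{(i)})=0$. The relation of a circuit is unique up to a
scalar, so the $f_i$ are equal.

(b), (c) Let $Z$ be the Zariski limit of $(P,\beta)$. Choose an index $\nu_0$, satisfying the hypothesis, whose point
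$(P_0,\beta_0)$ is a smooth point of $Z$. Use the minors chosen for $\nu_0$ as functions on $Z\times\X$. By density the
relation holds on $Z\times\X$. The $f_i$ are affine-linear in $P$, so they are equal on the product of $Z$ with our
branch. Thus $\sum_iC_i\tilde\Omega(P,\beta;s_i)=0$ over the completed local ring $\mathcal O$ of this product at
$(P_0,\beta_0,\mathbf x_*)$. This ring is a domain.

Write $\dot P=P-P_0$ and $\dot\beta=\beta-\beta_0$. By definition, $\tilde\Omega(P,\beta;s)$ is obtained from
$\tilde\Omega(P_0,\beta_0;s)$ by applying
\[
\exp\bigl(\tfrac h2\dot P[\partial-L/h]+h\dot\beta\cdot(\partial-L/h)\bigr).
\]
Up to an invertible scalar, this is $\exp(\frac h2\dot P[\partial]+h\dot\beta\cdot\partial)$ followed by
$s\mapsto s-\dot PL$. Theorem~\ref{thm:const} allows us to keep only the terms with no explicit power of $h$:
\begin{equation}\label{eq:rel2}
\sum_iC_i\,\tilde\Omega(P_0,\beta_0;s_i')=0,\qquad s_i'=s_i-\dot PL .
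\end{equation}
Let $x_i'$ be the point with coordinate $s_i'$ for the matrix $P_0$, and mark the associated quantities with primes. Then
\eqref{eq:rel2} reads $\sum_ie^{f_i'/h}g_i=0$, where
\[
g_i=C_ie^{\beta_0\cdot\lambda_i'}(\Delta_i')^{-1/2}\,\tilde\Phi(P_0,\beta_0;x_i')\in\mathcal O[[h]].
\]

Exponentials $e^{f/h}$, with distinct $f$ in the maximal ideal, are linearly independent over $\mathcal O[[h]]$. Indeed,
normalize a shortest relation to have a term $g$ with exponent $0$, and apply $h^2(g\partial_h-\partial_hg)$. This removes
that term and replaces any other $e^{f/h}\tilde g$ by
$e^{f/h}(h^2(g\partial_h\tilde g-\tilde g\partial_hg)-fg\tilde g)$, which is nonzero by comparison of orders in $h$.

So the $g_i$ with a common value of $f_i'$ have sum zero. No nonempty proper subfamily has sum zero, as we see by setting
$(P,\beta)=(P_0,\beta_0)$. Hence $\sum_ig_i=0$. Its coefficients are holomorphic on a common neighbourhood of
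$(P_0,\beta_0,\mathbf x_*)$, and so they vanish there.

Now fix a general point of the branch near $\mathbf x_*$, and let $(P,\beta)$ vary in $Z$. Let $\mathbb E$ be the field of
meromorphic germs on $Z$ that are algebraic over the field generated by the exponentials of affine-linear functions of
$P$. Each $s_i'$ is affine-linear in $P$, and
\[
M_0^{-1}s_i'=A_0(u_i'-u_*)-(w_i'-w_*).
\]
Since $A_0$ is rational, a multiple of this equation exponentiates to a nondegenerate algebraic system for $x_i'$. So the
coordinates of $x_i'$ lie in $\mathbb E$. Also $\beta_0\cdot\lambda_i'=A_0^{-1}b_0\cdot(s_i'-t_i')$ with $A_0^{-1}b_0$ rational,
so $e^{\beta_0\cdot\lambda_i'}\in\mathbb E$. Cramer's rule applied to $\sum_ig_i=0$ gives $C_i/C_j\in\mathbb E$. Therefore
\[
g\,e^l\in\mathbb E,\qquad\text{where}\quad g=\frac{\mu_i^2\Delta_i}{\mu_j^2\Delta_j}\in\C(Z)^\times,\quad
l=-2\beta\cdot(\lambda_i-\lambda_j).
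\]
Exponentials of regular functions on $Z$ that are distinct modulo constants are linearly independent over $\C(Z)$. Apply
this to an algebraic equation for $ge^l$. It shows first that $l$ agrees on $Z$ with an affine-linear function of $P$.
Then $g\in\mathbb E$, and the same independence shows that $g$ is constant on $Z$.

Since $P$ is bounded, $l=O(1)$. This is (b) at general points of the branch, hence at all points. If $m=2$, then
$\mu_1=-\mu_2$, because both series have constant term $1$. So $g=\Delta_1/\Delta_2$, which gives (c).
\end{proof}

\section{The limit of the Nahm points}\label{sec:limit}
\begin{proposition}\label{prop:limit}
For any sequence of modular data, the limit $x_*$ of the Nahm points lies in $(0,1)^r$, and
\begin{equation}\label{eq:iso}
u^0\cdot w_*=u_*\cdot w^0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\X$ be the Zariski limit of the Nahm points. By Propositions~\ref{prop:cancel}(a) and \ref{prop:height}(b),
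$\Phi(A,B;x)=e^{ch}$ on $\X$, wherever it is defined. So Theorem~\ref{thm:rigid} applies to $\X\times\{x'\}$ for any base
point $x'\in\X\cap(0,1)^r$.

\emph{The limit is interior.} Choose such an $x'$. For this base point
\[
\Delta(x)=\frac{\det(A^{-1}+Y(x))}{\det(A^{-1}+Y(x'))}=\frac{\det J(E,x)}{\det J(E,x')}\prod_i\frac{x_i'}{x_i}.
\]
By Theorem~\ref{thm:rigid}(c), this rational function on $\X$ is independent of $\nu$. So for a suitable fixed $E_0$ with
$0<E_0<1$,
\[
\det J(E,x^0)\det J(E_0,x')=\det J(E_0,x^0)\det J(E,x').
\]
Let $E\to E_\infty$ and $x^0\to x_*$. By Lemma~\ref{lem:J} the right side has a nonzero limit, so $J(E_\infty,x_*)$ is
invertible.

If $x_*$ were on the boundary, $(u^0,w^0)$ would be unbounded. Let $(\bar u,\bar w)\ne0$ be its limiting direction. The
Nahm equations give $E_\infty\bar w=(1-E_\infty)\bar u$. Moreover $\bar u_i=0$ unless $x_{*i}=0$, and $\bar w_i=0$ unless
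$x_{*i}=1$. So the nonzero vector $(\bar w_i/d_i-\bar u_i)_i$ would lie in the kernel of $J(E_\infty,x_*)$, a contradiction.

\emph{The identity.} We may assume $\dim\X\ge1$. Take $x_*\in\X$ as the base point. Theorem~\ref{thm:rigid}(a), for one
index $\nu$, gives $U+L\cdot s=0$ on $\X$ near $x_*$. By \eqref{eq:coords}, $\varphi(w)$ then agrees with a polynomial $R$ of
degree at most two in $v=(u,w)$. So
\[
u\cdot dw+dR(v)=0,
\]
and this persists under analytic continuation along the smooth locus of $\X$.

For a prime divisor $D$ on a smooth projective model of $\X$, put $v_D=(d_i^{-1}\ord_Dx_i,\ \ord_D(1-x_i))_i$. Let
$\Lambda\subset\R^{2r}$ be the span of these vectors. A loop around $D$ changes $v$ by $-2\pi iv_D$. Subtract the two
identities and take the residue along any $D'$. We get $u_D\cdot w_{D'}+\nabla^2R(v_D,v_{D'})=0$. Hence the alternating form
$\{v,v'\}=u\cdot w'-u'\cdot w$ vanishes on $\Lambda$.

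A monomial in the $x_i$ and $1-x_i$ without zeros or poles is constant. Therefore $\Re v\in v_*+\Lambda$ throughout $\X$, and
\[
\{v_D,v_*\}=\{v_D,\Re v\}=\sum_id_i^{-1}\bigl(\ord_D(1-x_i)\log|x_i|-\ord_D(x_i)\log|1-x_i|\bigr).
\]
Each summand tends to $0$ as we approach a general point of $D$. So $\{\Lambda,v_*\}=0$. As $v^0\in v_*+\Lambda$, we get
$\{v^0,v_*\}=0$.
\end{proof}

From now on the data are modular, and the base point $x_*$ is the limit of their Nahm points.

\section{Cancellation along a fine lattice}\label{sec:lattice}
The relations in Proposition~\ref{prop:cancel}(b) can have unboundedly many terms. In this section we break them into
bounded ones, to which Theorem~\ref{thm:rigid} applies. Fix a sequence of integers $j$. All twists are taken in the
support of $\chi_j$.

\subsection{Blocks}
The \emph{label} of a twist with $\|\xi\|<\eta$ is the triple $(V(\xi),\ \|\xi\|^2,\ \lambda\bmod\mathcal B)$. A \emph{block} is
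a finite set of small twists with a common label, whose amplitudes have sum zero. A sequence $\T$ of sets of twists is
\emph{null} if, for almost all $\nu$ and for every label, the amplitudes of the points of $\T$ with that label have sum
zero. Finite disjoint unions of null sets are null, and so is the complement of one null set in another.

\begin{lemma}\label{lem:block}
A finite set of small twists with a common value of $V$, whose amplitudes have sum zero, is a disjoint union of blocks.
\end{lemma}
\begin{proof}
Consider twists $\xi_1,\dots,\xi_m$ in the set whose series $\Phi(A,B;x(\xi_i))$ form a circuit. The Zariski limit $\X$ of
$(x(\xi_i))_i$ contains $\mathbf x_*$. Linear dependence is the vanishing of minors, so it extends to $\X$ by
Proposition~\ref{prop:height}(b). Independence of the proper subfamilies is an open condition. So
Theorem~\ref{thm:rigid} applies.

The vector $L$ is real and $s(\xi_i)-s(\xi_1)$ is purely imaginary. By part (a) of that theorem, $\Re U$ has the same value
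at all $\xi_i$, and by \eqref{eq:V} so does $\|\xi\|^2$. With part (b), the label is constant on the circuit. Every linear
relation is a sum of relations supported on circuits, so the given relation splits according to labels.
\end{proof}

Let $\Gamma$ be a lattice of rank $\rho\ge1$ in a subspace $W\subset\R^r$, generated by small vectors and preserving the
support of $\chi_j$. Choose an LLL-reduced basis $\delta_1,\dots,\delta_\rho$ for $\|\cdot\|$. Let
$\epsilon_1,\dots,\epsilon_l$ represent the distinct orders of magnitude of the $\|\delta_i\|$, with
$\epsilon_k=o(\epsilon_{k+1})$, and put $\epsilon_0=0$. Let $\Gamma_k$ be generated by the $\delta_i$ of length $O(\epsilon_k)$,
and let $\Gamma_k^\circ$ be the set of their combinations with fixed integer coefficients. Let $\pr_k$ be the orthogonal
projection, for $\|\cdot\|$, onto the span of $\Gamma_k$. Reducedness gives
\begin{equation}\label{eq:LLL}
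\sum_i|m_i|\,\|\delta_i\|\le C_r\Bigl\|\sum_im_i\delta_i\Bigr\|,\qquad \|\pr_k\delta_i\|=O(\epsilon_k)\quad\text{for all }i,k.
\end{equation}
Call $\xi$ \emph{$k$-reduced} if $\|\pr_i\xi\|=O(\epsilon_i)$ for all $i\le k$. The $k$-reduced points of a coset of
$\Gamma_k$ form one coset of $\Gamma_k^\circ$. All cosets below contain a small point, and then their reduced points are
small. A finite union of cosets of $\Gamma_k$ \emph{splits} if its $k$-reduced points form a disjoint union of blocks.

\subsection{Propagation}
Each block is a block for almost all $\nu$. The next lemma makes infinitely many such statements hold at once.

\begin{lemma}\label{lem:prop}
Let $\xi_1,\dots,\xi_m$ be small and distinct modulo $\Gamma_k$. If $\bigcup_i(\xi_i+\Gamma_k^\circ)$ is a disjoint union of
blocks, then $\bigcup_i(\xi_i+\Gamma_k)$ is null. In particular a union that splits is null.
\end{lemma}
\begin{proof}
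Write $\beta=\beta'+\beta''$, where $\beta'=O(1)$ and $\beta''$ annihilates $\mathcal B$. On a set with a common label the factor
$e^{\beta''\cdot\lambda}$ of \eqref{eq:amp} is constant, so it can be omitted. Collect the following bounded sequences in
one vector $\varpi$:
\begin{itemize}
\item $P$, $\beta'$, the bounded coordinates of $\beta$, and the inverses of its unbounded coordinates;
\item the vectors $s(\xi_i)$ and $2\pi iM\delta_n$;
\item the coefficients of $\|\xi\|^2$ and $\ell(\xi)$, as polynomials in the lattice coordinates on each coset;
\item finitely many complex numbers of modulus $1$ in which the values of the quadratic phase
$\chi_j(\xi)\e(-b\cdot H^{-1}\xi)/|\chi_j(\xi)|$ on these cosets are fixed Laurent monomials.
\end{itemize}
Regard a block as a fixed set of coset indices and lattice coordinates. By \eqref{eq:V} and \eqref{eq:amp}, the block
conditions are the vanishing at $\varpi$ of fixed functions, holomorphic near $\varpi_\infty=\lim\varpi$. We take one function
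for each power of $h$ and clear the denominators coming from $\beta$. For $\varpi$ in one fixed neighbourhood of
$\varpi_\infty$, the functions of a block are holomorphic as long as its coordinates $s(\xi)$ stay in a fixed ball. The
equations for $\|\xi\|^2$ are linear in $\varpi$, so for almost all $\nu$ they hold for all blocks at once.

Let $\mathcal S$ be the smallest analytic germ at $\varpi_\infty$ containing almost all $\varpi$; it exists by Noetherianity.
All our functions vanish on it. By resolution of singularities \cite{Hir}, a representative of $\mathcal S$ is the image of
a manifold under a proper map $\sigma$, such that locally each coordinate of $\sigma$ is zero or a monomial times a unit.
Lift $\varpi$ to a convergent sequence $y$, and take such local coordinates centred at its limit. For almost all $\nu$ and
all $\theta\in[0,1]$, each coordinate of $\sigma(\theta y)$ is at most twice the corresponding coordinate of $\varpi$ in absolute
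value.

Fix such a $\nu$, and take any block whose points have $\|\xi\|<\eta$ at this index. By \eqref{eq:LLL}, its coordinates
$s(\xi)$ stay $O(\eta)$ along the path $\sigma(\theta y)$. So its functions are analytic in $\theta\in[0,1]$. They vanish for
$\theta$ near $0$, and hence for $\theta=1$. These blocks partition the points of the cosets in the ball.
\end{proof}

\subsection{Induction over the scales}
Let $f$ be one of the functions
\[
f_0=-\|\xi\|^2,\qquad f_1=\Re V+\theta\,\Im V\quad\text{with }\theta=o(1),
\]
on the ball $\|\xi\|<\eta$. It depends only on the label. Its Hessian is $\asymp-\|\cdot\|^2$ and its gradient at $0$ is
$o(1)$. So on the real span of a coset of $\Gamma_k$ it has its maximum at a small point $\xi^\sharp$. The points of the
coset where $f$ is within $O(\epsilon_k^2)$ of its maximum on the coset are those within $O(\epsilon_k)$ of $\xi^\sharp$.

For a nonempty finite union $\T$ of cosets of $\Gamma_k$, call $\xi\in\T$ \emph{high} if
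$f(\xi)\ge\max_\T f-O(\epsilon_k^2)$.

\begin{lemma}\label{lem:scales}
Suppose that, for every high $\xi\in\T$, the amplitudes of the points of $\T$ with the same $f$ and $V$ as $\xi$ have sum
zero. Then the union $\T'$ of the cosets in $\T$ that contain a high point splits.
\end{lemma}
\begin{proof}
We use induction on $k$, for both functions together. The case $k=0$ is Lemma~\ref{lem:block}.

Let $k\ge1$, and divide $\T$ into cosets of $\Gamma_{k-1}$, which we call slices. For each fixed $R$, only finitely many
slices have their maximum of $f$ within $R\epsilon_k^2$ of $\max_\T f$. We remove slices in stages. Suppose that a null
union of finitely many slices has been removed. Let $\T_1$ be the union of the remaining slices whose maximum is within
$\epsilon_k^2$ of the largest remaining maximum. Since $\epsilon_{k-1}=o(\epsilon_k)$, no other remaining slice reaches the
level of a high point of $\T_1$. Such a point is also high in $\T$, and the removed set contributes zero to every level
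of $(f,V)$. So $\T_1$ satisfies the hypothesis for $k-1$. By induction we can remove a union of slices that splits and
includes a highest remaining slice. It is null by Lemma~\ref{lem:prop}.

This process removes exactly the slices that contain a high point of $\T$, each after finitely many stages. In each
coset of $\T'$ these slices are indexed by $\Gamma_k^\circ/\Gamma_{k-1}^\circ$. By \eqref{eq:LLL}, their $(k-1)$-reduced points
form a set $\xi'+\Gamma_k^\circ$ with $\xi'$ small. We have divided the union of these sets into blocks, so $\T'$ is null by
Lemma~\ref{lem:prop}.

If $f=f_0$, then $\pr_k\xi^\sharp=0$. So each $\xi'$ is $k$-reduced, and $\T'$ splits. If $f=f_1$, the null set $\T'$
satisfies the hypothesis for $f_0$. Some nonempty union of its cosets therefore splits, and the complement is again
null. Repeating this exhausts $\T'$.
\end{proof}

\begin{proposition}\label{prop:split}
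Let $\mathcal C$ be a coset of $\Gamma$ that contains a small point and contains all small points of the support of $\chi_j$.
If $\sup_{0\ne\xi\in W}|u^0\cdot\xi|/\|\xi\|$ is not $o(1)$, then $\mathcal C$ splits.
\end{proposition}
\begin{proof}
Take a small $\xi_1\in\mathcal C$ and a positive $\theta=o(1)$ with $\|\xi_1\|+\epsilon_l=o(\theta)$. By \eqref{eq:V2},
$\max_{\mathcal C}f_1-V(0)\gg\theta^2$. So every high point has $f_1>V(0)\ge\Re V$, and hence $\Im V>0$. High points are small,
and so are all twists with the same value of $V$. Proposition~\ref{prop:cancel}(b) now gives the hypothesis of
Lemma~\ref{lem:scales} for $k=l$.
\end{proof}

\section{The theta obstruction}\label{sec:theta}
Let $\Xi=\Z^r+A\Z^r$. Let $\rho$ be the number of its successive minima for $\|\cdot\|$ that are $o(1)$, and let $W$ be the
span of the corresponding vectors. Let $W^\perp$ be the annihilator of $W$ for the dot product.

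\begin{lemma}\label{lem:W}
The subspace $W$ and the restriction of the quadratic form $A$ to $W^\perp$ are fixed. The space $W^\perp$ has a fixed basis
of integer vectors $n$ with $An\in\Z^r$.
\end{lemma}
\begin{proof}
The dual lattice of $\Xi$ is $\{n\in\Z^r:An\in\Z^r\}$, and the dual quadratic form is $H$. By Mahler's transference theorem
this lattice has $r-\rho$ independent vectors with $H[n]=O(1)$. Their products with small vectors of $\Xi$ are integers of
size $o(1)$, so they span $W^\perp$. They are bounded, since $H\ge Y^{-1}$, and hence fixed. The numbers $n\cdot An'$ are
bounded integers, and hence fixed too.
\end{proof}

\begin{theorem}\label{thm:orth}
If $W\ne0$, then $\sup_{0\ne\xi\in W}|u^0\cdot\xi|/\|\xi\|=o(1)$.
\end{theorem}
\begin{proof}
Suppose not. We apply Proposition~\ref{prop:split} at the cusps $j=kj_0j_1$, $1\le k\le2^\rho$, for suitable $j_0$ and $j_1$.

\emph{The choice of $j_1$.} Let $n_1,\dots,n_{r-\rho}$ be a fixed basis of $W^\perp\cap\Z^r$. Choose a fixed $j_1\ge1$ with
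$j_1An_i\in2\Z^r$ for all $i$. Let $G'$ be the smallest closed subgroup of $(S^1)^{r-\rho}$ that contains
$\vartheta=(\e(j_1B\cdot n_i))_i$ for almost all $\nu$. After multiplying $j_1$ by the number of components, $G'$ is connected.

Let $\psi_k(\xi)$ be the mean of $\e(\frac12kj_1A[n]-\xi\cdot n)$. The function $\e(\frac12kj_1A[n])$ is invariant under the
$n_i$, so the support of $\psi_k$ lies in $W+\Z^r$. By Lemma~\ref{lem:gauss}, its intersection $\Sigma_k$ with $W$ is a coset
of $(\Z^r+kj_1A\Z^r)\cap W$ contained in $\frac12\Xi\cap W$. These lattices have bounded index in $\frac12\Xi\cap W$. So they
have the same scales and the same $l$-reduced points, which we simply call reduced.

Identify $\frac12\Xi\cap W$ with $\Z^\rho$ by a reduced basis. Then each $\Sigma_k$ is a fixed coset, and its reduced points
are those with fixed coordinates. There is a tuple $\omega$ of roots of unity, of fixed length, and there are fixed Laurent
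monomials $\mathsf m_{k,\xi}$, such that $\psi_k(\xi)$ is proportional to $\mathsf m_{k,\xi}(\omega)$ on $\Sigma_k$. Let $G$ be the
smallest closed subgroup of the compact torus that contains almost all $\omega$, and let $G^0$ be its identity component.

\emph{The choice of $j_0$.} Let $N$ be a common multiple of the denominators of $\frac12A$, $B$ and $\frac12\Xi$ and of the
orders of the entries of $\omega$. Let $j_0$ run through the units modulo $N$, with inverse $\bar\jmath$. Consider the limit
of the distributions of $(\omega^{\bar\jmath},\vartheta^{j_0})$ in $G\times G'$.

By minimality of $G$ and $G'$, a character of infinite order takes a value of unbounded order at $(\omega,1)$ or at
$(1,\vartheta)$. Its mean is therefore a normalized Kloosterman sum to a modulus $N'\to\infty$, whose two coefficients have no
common factor with $N'$. The Weil--Estermann bound \cite[Cor.~11.12]{IK} for the unnormalized sum is $\sqrt{N'}$ times the
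number of divisors of $N'$, so the mean tends to zero. Thus the limit measure is invariant under $G^0\times G'$, and its
support contains $G_1\times G'$ for some component $G_1$ of $G$.

There are countably many semialgebraic subsets of $G$ defined over $\Q$, and their boundaries in $G$ are nowhere dense.
Choose $\omega_\infty\in G_1$ on none of these boundaries. Then choose the sequence $j_0$ so that
\[
\omega^{\bar\jmath}\to\omega_\infty,\qquad \vartheta^{j_0}\to1 .
\]

\emph{The cosets.} The second limit shows that $j_0j_1B$ is within $o(1)$ of $W+\Z^r$. Also
$\Z^r+j_0j_1A\Z^r=\Z^r+j_1A\Z^r$. So there are $n_0\in\Z^r$ and a small reduced vector
$\xi_*\equiv j_0j_1(B+An_0)\pmod{\Z^r}$. For $j=kj_0j_1$, the function $\e(jQ(n+n_0))$ is a constant multiple of
$\e(\frac12jA[n]+k\xi_*\cdot n)$.

Let $\psi_k'(\xi)$ be the mean of $\e(\frac12jA[n]-\xi\cdot n)$. The substitution $n\mapsto\bar\jmath n$ shows that $\psi_k'(\xi)$ is
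the image of $\psi_k(\xi)$ under the automorphism $\e(1/N)\mapsto\e(\bar\jmath/N)$. So $\psi_k'$ has the same support as $\psi_k$,
and on $\Sigma_k$
\[
\psi_k'(\xi)\propto\mathsf m_{k,\xi}(\omega^{\bar\jmath}),\qquad
\chi_j(k\xi_*+\xi)\propto\psi_k'(\xi)\,\e(-n_0\cdot\xi).
\]
A small vector of $W+\Z^r$ lies in $W$, since $H[n_i]=O(1)$. Hence $k\xi_*+\Sigma_k$ contains all small points of the support
of $\chi_j$, and it splits by Proposition~\ref{prop:split}.

We obtain a fixed partition of each $\Sigma_k$ into finite sets $\mathfrak g$ such that $k\xi_*+\mathfrak g$ is a block. As
before, for almost all $\nu$ the norm $\|k\xi_*+\xi\|$ is constant on all the $\mathfrak g$ at once. Take the constant term in
the relation of a block and omit the common factor $e^{\beta''\cdot\lambda}$. Since $e^{\beta'\cdot\lambda}\Delta^{-1/2}\to1$, we get
in the limit
\begin{equation}\label{eq:lim}
\sum_{\xi\in\mathfrak g}\mathsf m_{k,\xi}(\omega_\infty)\,\chi(\xi)=0\qquad\text{for all $k$ and all $\mathfrak g$}.
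\end{equation}
Here $\chi=\lim\e(-(n_0+H^{-1}b)\cdot\xi)$ is a unitary character of $\Z^\rho$ that does not depend on $k$.

\emph{Exact vanishing.} Consider the points of $G$ that satisfy \eqref{eq:lim}, in place of $\omega_\infty$, for some unitary
character $\chi$. By Noetherianity and the Tarski--Seidenberg theorem they form a semialgebraic set defined over $\Q$. It
contains $\omega_\infty$, hence a neighbourhood of $\omega_\infty$ in $G$, hence almost all $\omega^{\bar\jmath}$.

Fix an index $\nu$ for which this holds and the norms are constant on the blocks. Let $\xi_W$ be the orthogonal projection
of $\xi_*$ to $W$. There is $y\in\R^r/W^\perp$ such that, for all $T>0$ and $1\le k\le2^\rho$,
\[
\sum_{\xi\in\Sigma_k}\psi_k'(\xi)\,\e(y\cdot\xi)\,e^{-\pi\|\xi+k\xi_W\|^2/T}=0 .
\]
Let $\Pi=\Z^r/(W^\perp\cap\Z^r)$, the dual lattice of $W\cap\Z^r$, and let $\|\cdot\|_*$ be the dual norm. Poisson summation
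turns the last identity into
\[
\sum_{n\in\Pi}z_n^{\,k}\,e^{-\pi T\|n-y\|_*^2}=0,\qquad z_n=\e\bigl(\tfrac12j_0j_1A[n]+\xi_W\cdot n\bigr).
\]
Let $T\to\infty$. Then $\sum z_n^k=0$ for $1\le k\le2^\rho$, the sum being over the points of $\Pi$ closest to $y$. There are at
most $2^\rho$ such points: the midpoint of two that are congruent modulo $2\Pi$ would be a closer one. Since the $z_n$ are
nonzero, this contradicts the nonvanishing of the Vandermonde determinant of their distinct values.
\end{proof}

\section{Convexity: proof of Theorem~\ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of modular data with pairwise distinct Nahm points $x^0$. By
Proposition~\ref{prop:limit} their limit $x_*$ lies in $(0,1)^r$. By Theorem~\ref{thm:orth} and duality of norms, there is a
real vector $n\in W^\perp$ with $H[u^0-n]=o(1)$; if $W=0$, take $n=u^0$. Then $n\to u_*$. Since $W^\perp$ is fixed,
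$u_*\in W^\perp$.

By Lemma~\ref{lem:W} the form $A$ is fixed on $W^\perp$, and $A[u^0-n]=o(1)$. So
\[
A[u_*]=\lim A[n]=\lim A[u^0]=\lim u^0\cdot w^0=u_*\cdot w_* .
\]
This is an exact equality, because the left side does not depend on $\nu$. Using $Au^0=w^0$ and \eqref{eq:iso}, we obtain
\[
A[u^0-u_*]=u^0\cdot w^0-2\,u_*\cdot w^0+u_*\cdot w_*=(u^0-u_*)\cdot(w^0-w_*).
\]
The right side is at most $0$, since each $w_i$ is a decreasing function of $u_i$. As $A$ is positive definite,
$x^0=x_*$ for almost all $\nu$. This contradicts the choice of the sequence.
\end{proof}

\end{document}
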